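\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand\C{\mathbf{C}}
\newcommand\R{\mathbf{R}}
\newcommand\Q{\mathbf{Q}}
\newcommand\E{\mathbf{E}}
\newcommand\D{\mathbf{D}}
\newcommand\Db{\overline{\mathbf{D}}}
\newcommand\T{\mathbf{T}}
\newcommand\CP{\mathcal{P}}
\newcommand\ep{\varepsilon}
\newcommand\row{\mathbf{r}}
\newcommand\col{\mathbf{c}}
\newcommand\per{\operatorname{per}}
\newcommand\tr{\operatorname{tr}}
\newcommand\rad{\operatorname{rad}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

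\title{A sharp threshold for permanents near the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex matrix $A$ of any order has non-zero permanent whenever $\|A-I\|\le 1/3$ in operator norm. On every smaller ball, the permanent can be approximated to relative error $\ep$ in randomized polynomial time. The constant is optimal: on every larger ball the permanent has zeros, and approximating it is \#P-hard.

We apply this to the problem, raised in linear optics, of describing the matrices of norm at most one that have large permanent. We prove the upper bound conjectured by Berkowitz and Devlin, and a matching lower bound inside the ball. The method also shows that the Ising partition function has no zeros for complex couplings of operator norm less than $1/2$.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $A=(a_{ij})$ be a complex matrix of order $n$, and let $\|A\|$ be its operator norm. If $\|A\|\le1$, then $\per(A)$ is a transition amplitude of $n$ photons in a linear-optical network \cite{AA}, and $|\per(A)|\le 1$. Equality holds on the group $\CP_n$ of products of a permutation matrix and a diagonal unitary matrix. The following problem comes from the work of Aaronson and Hance \cite{AH}, and is the starting point of the paper of Aaronson and Nguyen \cite{AN}.

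\begin{question}\label{question:large}
Which matrices with $\|A\|\le 1$ satisfy $|\per(A)|\ge n^{-C}$?
\end{question}

Aaronson and Nguyen treated a related problem, on orthogonal matrices that preserve many vertices of the hypercube. Berkowitz and Devlin \cite{BD} bounded the permanent itself in terms of the \emph{deficiency}
$$\Delta(A):=\sum_{i=1}^n\Big(1-\max_j|a_{ij}|\Big).$$
For $\|A\|\le 1$ they proved $|\per(A)|\le 2\exp(-c\Delta^2/n)$, and $|\per(A)|\le (n+6)\exp(-c\sqrt\Delta)$ when $A$ is real. They conjectured a bound of the form $n^{O(1)}e^{-c\Delta}$.

Results of this kind say that a matrix with large permanent is close to $\CP_n$. To go in the other direction one has to rule out cancellation among the $n!$ terms of the permanent. Multiplying by an element of $\CP_n$, one may work near the identity.

\begin{question}\label{question:ball}
Is there $r>0$, independent of $n$, such that $\|A-I\|\le r$ implies $\per(A)\neq0$? How far from the identity can the permanent be computed with small relative error?
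\end{question}

The results we know of need either absolute summability or positivity. If the absolute row sums of $A-I$ are at most a constant less than $1$, then $\per(A)\ne0$ by Brenner \cite{Br}. In that case Barvinok \cite{Ba2} gave a quasi-polynomial approximation algorithm, and Mann \cite{Mann} recently gave a randomized polynomial one. In terms of the operator norm this covers only a ball of radius about $n^{-1/2}$. There are also randomized polynomial algorithms for non-negative matrices \cite{JSV}, and for Hermitian matrices with eigenvalues in $[1,2]$ \cite{Ba3}. Gurvits's algorithm \cite{Gu} applies to all matrices, but its error $\ep\|A\|^n$ is additive, and is typically far larger than the permanent.

We answer both parts of Question \ref{question:ball}, with the exact constant.

\begin{theorem}[Main theorem]\label{theorem:main}
The following hold for complex square matrices.
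\begin{enumerate}[(i)]
\item If $\|A-I\|\le 1/3$, then $\per(A)\neq0$. More precisely,
$$\per(A)=\frac{1}{\det(2I-A)}\prod_{k=1}^n(1-\theta_k)\quad\text{for some }\theta_k\in\C\text{ with }|\theta_k|\le\|A-I\|^2.$$
\item Fix $0<r<1/3$. Given $0<\ep<1$ and a matrix $A$ over $\Q(i)$ with $\|A-I\|\le r$, a randomized algorithm finds $\widehat Z$ such that
$$|\widehat Z-\per(A)|\le\ep|\per(A)|$$
with probability at least $3/4$, in time polynomial in $1/\ep$ and the size of the input. A deterministic algorithm achieves the same error with $n^{O_r(\log(2n/\ep))}$ arithmetic operations.
\item Fix $r>1/3$. Then some $A$ with $\|A-I\|<r$ has $\per(A)=0$. Moreover, approximating $|\per(A)|$ within a factor of $2$, for matrices over $\Q(i)$ with $\|A-I\|\le r$, is \#P-hard.
\end{enumerate}
\end{theorem}

After scaling by $2/3$, the matrices of \cite{Ba3} are exactly the Hermitian matrices in the ball of (i). We now give three applications of the theorem and its proof.

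The first is to Question \ref{question:large}.

\begin{theorem}\label{theorem:large}
Let $A$ be a complex matrix with $\|A\|\le1$.
\begin{enumerate}[(i)]
\item One has $|\per(A)|\le e^{-\Delta(A)/18}$. Moreover, some $P\in\CP_n$ satisfies $\|A-P\|_{HS}^2\le7\Delta(A)$, where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.
\item If $\|A-P\|\le r<1/3$ for some $P\in\CP_n$, then $|\per(A)|\ge e^{-11\Delta(A)/(1-3r)}$.
\end{enumerate}
\end{theorem}

Part (i) proves the conjecture of Berkowitz and Devlin, with no polynomial factor. Its proof is short and independent of Theorem \ref{theorem:main}. Thus $|\per(A)|\ge n^{-O(1)}$ forces $\Delta(A)=O(\log n)$, and for matrices within a fixed distance $r<1/3$ of $\CP_n$ the two conditions are equivalent.

Every matrix in Question \ref{question:large} meets this distance condition up to a term of rank $O(\log n)$, because by (i) only $O(\log n)$ singular values of $A-P$ exceed $1/4$. Some such exception is needed: the direct sum of $\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and an identity matrix has bounded deficiency and permanent zero.

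The second application is to linear optics. Let $U=e^{-iH}$, where $H$ is Hermitian and $\|H\|\le\tau$ for a fixed $\tau<\arcsin(1/3)$. Then $\|(\cos\tau)U-I\|\le\sin\tau<1/3$. So the amplitude $\per(U)$ for $n$ photons to return to their initial modes is non-zero, and can be approximated classically with small relative error. No locality or sparsity of $H$ is required, and the amplitude may be exponentially small.

The third application is to the hypercube $\{-1,1\}^n$, and to products of spheres. For a complex symmetric matrix $J$, let
$$Z_N(J):=\E\exp\Big(\frac12\sum_{i,j}J_{ij}\,x_i\cdot x_j\Big),$$
where the $x_i$ are independent uniform unit vectors in $\R^N$. The case $N=1$ is the Ising model without external field.

\begin{theorem}\label{theorem:spin}
If $\|J\|<N/2$, then $Z_N(J)\ne0$. For fixed $r<1/2$ and $\|J\|\le r$, one can compute $Z_1(J)$ to relative error $\ep$ deterministically, with $n^{O_r(\log(2n/\ep))}$ arithmetic operations.
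\end{theorem}

Adding a scalar matrix to $J$ multiplies $Z_N$ by an explicit non-zero factor. For real $J$ the hypothesis therefore amounts to $\lambda_{\max}(J)-\lambda_{\min}(J)<N$. This is the spectral condition of Bauerschmidt and Bodineau \cite{BB} and of Eldan, Koehler and Zeitouni \cite{EKZ}. Their results concern real couplings, allow external fields, and lead to randomized algorithms. For $N=1$, approximation is NP-hard beyond this condition \cite{GKK}. The earlier worst-case zero-free regions that we know of, such as \cite{BaBa}, control absolute row sums or degrees.

\section{Averages of inverse determinants}\label{section:general}

Both $\per(A)$ and $Z_N(J)$ can be written as averages of a negative power of a determinant. We state one theorem for such averages.

Let $\D$ be the open unit disc. Fix $\alpha>0$, $0<\beta<1$, and a complex matrix $B=(b_{ij})$ of order $n$ with $\|B\|\le\beta$. Put
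$$\Omega:=\{t\in\C^n:|t_i|<1/\beta\text{ for all }i\},\qquad f(t):=\det(I-TB)^{-\alpha},$$
where $T$ is the diagonal matrix with entries $t_1,\dots,t_n$. As $\|TB\|<1$ on $\Omega$, the function $f$ is holomorphic and non-zero there. We take the branch with $f(0)=1$.

We will average $f$ over independent random variables in $\Db$. The argument of $f$ can vary by an amount of order $n$, so such an average may involve exponential cancellation. The following property lets us replace a complex weight by a displacement of the variable.

\begin{definition}\label{definition:tilt}
A random variable $Y\in\Db$ is \emph{$\alpha$-tiltable} if there are random variables $Y(s)\in\Db$, $s\in\D$, on a common probability space, such that $s\mapsto Y(s)$ is holomorphic for every sample point, and
\begin{equation}\label{eqn:tilt}
\E\big[p(Y)(1-sY)^{-\alpha}\big]=\E\big[(1-sY)^{-\alpha}\big]\cdot\E\,p(Y(s))
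\end{equation}
for all $s\in\D$ and all $p$ holomorphic in a neighbourhood of $\Db$.
\end{definition}

\begin{example}[Constants]\label{example:constant}
A constant $y\in\Db$ is $\alpha$-tiltable for every $\alpha$, with $Y(s)=y$.
\end{example}

\begin{example}[One photon]\label{example:photon}
Let $\nu$ be the probability measure $(1+\cos\phi)\,d\phi/2\pi$ on the unit circle $\T=\{e^{i\phi}\}$, and let $\xi$ have law $\nu$. Then $\E\xi=1/2$ and $\E\xi^k=0$ for $k\ge2$. Hence $\E p(w\xi)=p(0)+wp'(0)/2$ for $|w|\le1$. For $Y=2\xi/3$ this gives
$$\E\,\frac{p(Y)}{1-sY}=p(0)+\frac{p'(0)+sp(0)}3=\Big(1+\frac s3\Big)\Big(p(0)+\frac{p'(0)}{3+s}\Big).$$
So $Y$ is $1$-tiltable, with
$$\E(1-sY)^{-1}=1+\frac s3,\qquad Y(s)=\frac{2\xi}{3+s}.$$
The requirement $|Y(s)|\le1$ is the source of the constant $1/3$.
\end{example}

Next we define a Markov chain. Given $i$, let $B'$ and $T'$ be obtained from $B$ and $T$ by deleting row and column $i$. Let $\row_i$ and $\col_i$ be the $i$-th row and column of $B$ with the entry $b_{ii}$ removed. Set
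\begin{equation}\label{eqn:sigma}
\sigma_i(t):=b_{ii}+\row_i(I-T'B')^{-1}T'\col_i.
\end{equation}
This function is holomorphic on $\Omega$ and does not depend on $t_i$. Lemma \ref{lemma:schur} will show that $|\sigma_i|\le\beta$.

Let $Y_1,\dots,Y_n$ be $\alpha$-tiltable. To \emph{update} the $i$-th coordinate of $t\in\Omega$ is to replace $t_i$ by $Y_i(\sigma_i(t))$, using a fresh independent copy of the family $Y_i(\cdot)$. A \emph{sweep} updates the coordinates $1,\dots,n$ in turn.

\begin{theorem}[General form]\label{theorem:general}
Let $Y=(Y_1,\dots,Y_n)$ have independent $\alpha$-tiltable coordinates. Then $\E f(Y)\neq0$. For every holomorphic function $g$ on $\Omega$, the number
$$\langle g\rangle:=\frac{\E[f(Y)g(Y)]}{\E f(Y)}$$
lies in the convex hull of $g(\Db^n)$. If $t^{(m)}$ is the result of $m$ sweeps started at any point of $\Db^n$, then
\begin{equation}\label{eqn:mixing}
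\big|\E\,g(t^{(m)})-\langle g\rangle\big|\le2\beta^m\max_{\Db^n}|g|.
\end{equation}
\end{theorem}

In other words, the complex weight $f$ acts on holomorphic functions like a probability distribution, which can be sampled in a number of sweeps that does not depend on $n$.

Several ingredients have precedents. Writing a spin system as a superposition of inverse determinants goes back to Symanzik, and to Brydges, Fr\"ohlich and Spencer \cite{BFS}. Representing a complex weight by a probability measure on a complexified space is the idea of Parisi's complex Langevin method \cite{Pa}; see also Sj\"ostrand and Wang \cite{SW}. Liu, Wang, Yin and Yu \cite{LWYY} obtain zero-free regions from Markov chains with complex transition weights, whereas our transitions are true probabilities. The convex hull statement is akin to the convolution lemma of Ruscheweyh and Sheil-Small \cite{RS}, and the use of the Schwarz lemma follows Earle and Hamilton \cite{EH}.

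{\bf Notation.} For vectors, $\|\cdot\|$ is the Euclidean norm. For $S\subset[n]$, $B_S$ is the principal submatrix indexed by $S$. The empty matrix has permanent $1$.

We prove Theorem \ref{theorem:general} in Section \ref{section:chain}, and Theorem \ref{theorem:main} in Sections \ref{section:inside} and \ref{section:outside}. Theorems \ref{theorem:large} and \ref{theorem:spin} are proved in Sections \ref{section:large} and \ref{section:spin}. Section \ref{section:problems} lists open problems, and Appendix \ref{section:precision} deals with rounding errors.

\section{Treatment for general averages: proof of Theorem \ref{theorem:general}}\label{section:chain}

The operator norm enters through the following standard fact about Schur complements.

\begin{lemma}\label{lemma:schur}
For $t\in\Omega$ one has $|\sigma_i(t)|\le\beta$ and
\begin{equation}\label{eqn:factor}
f(t)=f_i(t)\,(1-t_i\sigma_i(t))^{-\alpha},
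\end{equation}
where $f_i(t)$ is the value of $f$ with $t_i$ replaced by $0$. For $t\in\Db^n$ one also has
\begin{equation}\label{eqn:sigma:small}
|\sigma_i(t)-b_{ii}|\le\frac{\|\row_i\|\,\|\col_i\|}{1-\beta}.
\end{equation}
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:schur})
List the $i$-th coordinate first. Put $v=(I-T'B')^{-1}T'\col_i$ and $w=\col_i+B'v$. Then $v=T'w$, and $B$ maps $(1,v)$ to $(\sigma_i,w)$. As $\beta\|T'\|\le1$,
$$|\sigma_i|^2+\|w\|^2\le\beta^2(1+\|v\|^2)\le\beta^2+\|w\|^2.$$
This gives $|\sigma_i|\le\beta$. The Schur complement formula reads
$$\det(I-TB)=\det(I-T'B')(1-t_i\sigma_i).$$
Since $|t_i\sigma_i|<1$, \eqref{eqn:factor} follows by continuation from $t_i=0$. Finally, \eqref{eqn:sigma:small} follows from \eqref{eqn:sigma}, because $\|(I-T'B')^{-1}\|\le1/(1-\beta)$ on $\Db^n$.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:general})
For $g$ holomorphic on $\Omega$, define
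$$(K_ig)(t):=\E\,g\big(t_1,\dots,t_{i-1},Y_i(\sigma_i(t)),t_{i+1},\dots,t_n\big).$$
The function under the expectation is holomorphic in $t$, and is locally bounded uniformly in the sample point. So $K_ig$ is holomorphic on $\Omega$. It does not depend on $t_i$. Let $K=K_1K_2\cdots K_n$. Then $(Kg)(t)$ is the expected value of $g$ after one sweep from $t$.

\begin{claim}[Invariance]\label{claim:invariance}
One has $\E[f(Y)(Kg)(Y)]=\E[f(Y)g(Y)]$.
\end{claim}

\begin{proof}(of Claim \ref{claim:invariance})
Condition on all $Y_j$ with $j\ne i$. Then $f_i$, $\sigma_i$ and $K_ig$ are constants. Write $\E_i$ for the average over $Y_i$. By \eqref{eqn:factor}, and by \eqref{eqn:tilt} with $s=\sigma_i$,
$$\E_i[fg]=f_i\cdot\E_i\big[(1-\sigma_iY_i)^{-\alpha}\big]\cdot K_ig=\E_i[f\cdot K_ig].$$
Thus each $K_i$ preserves $\E[fg]$, and so does $K$.
\end{proof}

Let $\rad(g)$ be the least radius of a closed disc that contains $g(\Db^n)$.

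\begin{claim}[Contraction]\label{claim:contraction}
The set $(Kg)(\Omega)$ lies in the convex hull of $g(\Db^n)$, and $\rad(Kg)\le\beta\rad(g)$.
\end{claim}

\begin{proof}(of Claim \ref{claim:contraction})
A sweep started anywhere in $\Omega$ ends in $\Db^n$. This gives the first statement.

For the second, we may assume after an affine change that $\rad(g)=1$ and $|g|\le1$ on $\Db^n$. Then $h=Kg$ satisfies $|h|\le1$ on all of $\Omega$. Put $a=h(0)$. If $|a|=1$, then $h$ is constant. Otherwise fix $t\in\Db^n$, and apply the Schwarz--Pick lemma to $z\mapsto h(zt/\beta)$ on $\D$, at $z=\beta$. We get
$$\left|\frac{h(t)-a}{1-\bar a\,h(t)}\right|\le\beta.$$
This confines $h(t)$ to a disc that does not depend on $t$ and has Euclidean radius $\beta(1-|a|^2)/(1-\beta^2|a|^2)\le\beta$.
\end{proof}

By Claim \ref{claim:contraction}, the convex hulls of the sets $(K^mg)(\Db^n)$ are nested and compact, with diameter at most $2\beta^m\rad(g)$. They shrink to a point $\ell(g)$ in the convex hull of $g(\Db^n)$, and
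$$|K^mg-\ell(g)|\le2\beta^m\rad(g)\quad\text{on }\Db^n.$$
By Claim \ref{claim:invariance},
$$\E[f(Y)g(Y)]=\lim_{m\to\infty}\E[f(Y)(K^mg)(Y)]=\ell(g)\,\E f(Y).$$
Taking $g=1/f$ gives $1=\ell(1/f)\,\E f(Y)$. Hence $\E f(Y)\ne0$. It follows that $\ell(g)=\langle g\rangle$ for every $g$, which proves the remaining assertions.
\end{proof}

\section{Treatment inside the ball: proof of Theorem \ref{theorem:main}(i) and (ii)}\label{section:inside}

Assume that $\|A-I\|\le r$ with $0<r<1/3$. We use the setting of Section \ref{section:general} with
$$\alpha=1,\qquad B=3(A-I),\qquad\beta=3r.$$
Fix $y\in\Db$. For $0\le k\le n$, let \emph{model $k$} be the choice in which $Y_1,\dots,Y_k$ are independent copies of the variable $2\xi/3$ of Example \ref{example:photon}, and $Y_{k+1}=\dots=Y_n=y$. Write $Z_k$ for $\E f(Y)$ in this model, and $\langle\cdot\rangle_k$ for the corresponding normalized average.

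\begin{lemma}[Product formula]\label{lemma:product}
One has
$$\per(A)=\frac1{\det(I-yB)}\prod_{k=1}^n\Big\langle(1-y\sigma_k)\Big(1+\frac{\sigma_k}3\Big)\Big\rangle_{k-1}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:product})
Clearly $Z_0=\det(I-yB)^{-1}$. By MacMahon's master theorem \cite{Mac}, the coefficient of $\prod_{i\in S}t_i$ in $\det(I-TB)^{-1}$ is $\per(B_S)$. In model $n$ this monomial has mean $3^{-|S|}$, and every monomial divisible by some $t_i^2$ has mean zero. The Taylor series of $f$ converges uniformly on $\Db^n$, so
$$Z_n=\sum_{S\subset[n]}3^{-|S|}\per(B_S)=\per(I+B/3)=\per(A).$$

Models $k-1$ and $k$ differ only in the $k$-th coordinate, on which $f_k$ and $\sigma_k$ do not depend. By \eqref{eqn:factor} and Example \ref{example:photon}, averaging over this coordinate gives $Z_k=\E[f_k\,(1+\sigma_k/3)]$. In model $k-1$ we have $f_k=(1-y\sigma_k)f$. Therefore
$$Z_k=Z_{k-1}\big\langle(1-y\sigma_k)(1+\sigma_k/3)\big\rangle_{k-1},$$
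and the lemma follows.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:main}(i))
The case $A=I$ is trivial. If $0<\|A-I\|<1/3$, take $r=\|A-I\|$ and $y=1/3$. Then $I-yB=2I-A$, and Lemma \ref{lemma:product} gives the required formula with
\begin{equation}\label{eqn:theta}
\theta_k=\langle\sigma_k^2\rangle_{k-1}/9.
\end{equation}
By Lemma \ref{lemma:schur} and the convex hull property, $|\theta_k|\le\beta^2/9=r^2$.

If $\|A-I\|=1/3$, apply this to $I+s(A-I)$. Let $s$ increase to $1$ along a sequence on which all the $\theta_k$ converge, and note that $2I-A$ is invertible.
\end{proof}

For the deterministic algorithm we use Barvinok's interpolation method \cite{Ba1}, in the following form.

\begin{lemma}\label{lemma:taylor}
Let $h$ be holomorphic and non-zero on $|z|<1/\beta$, with $h(0)=1$ and $|h|\le e^n$. Then $h(1)$ can be computed to relative error $\ep$ from the first $O_\beta(\log(2n/\ep))$ Taylor coefficients of $h$, with polynomially many arithmetic operations.
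\end{lemma}

\begin{proof}(of Lemma \ref{lemma:taylor})
Write $\log h=\sum_{k\ge1}u_kz^k$. Since $\Re\log h\le n$, the Borel--Carath\'eodory inequality gives $|u_k|\le2n\beta^k$. So the first $O_\beta(\log(2n/\ep))$ terms determine $\log h(1)$ to within $\ep/4$. They are found from the coefficients of $h$ by solving $h'=h\cdot(\log h)'$ recursively.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:main}(ii))
Take $y=1/3$, and choose
$$m=\left\lceil\frac{\log(2n/\ep)}{\log(1/\beta)}\right\rceil,\qquad L=\lceil4n/\ep^2\rceil.$$
For each $k$, run $m$ sweeps of model $k-1$ from $t=0$. Explicitly, the update is
\begin{equation}\label{eqn:update}
t_i\leftarrow\frac{2\xi}{3+\sigma_i(t)}\quad(i<k),\qquad t_i\leftarrow\frac13\quad(i\ge k),
\end{equation}
with a fresh $\xi$ of law $\nu$ each time. Record $1-\sigma_k(t)^2/9$ at the final point. Let $X_k$ be the mean of $L$ independent such records, using independent runs for different $k$. The algorithm outputs
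$$\widehat Z=\frac{W}{\det(2I-A)},\qquad W:=\prod_{k=1}^nX_k.$$

By \eqref{eqn:mixing} and \eqref{eqn:theta}, $|\E X_k-(1-\theta_k)|\le2\beta^m/9$. As $|1-\theta_k|\ge8/9$, the relative bias of $X_k$ is at most $\ep/8n$. Hence $\E\widehat Z$ has relative error at most $e^{\ep/8}-1\le\ep/4$.

Every record lies within $1/9$ of $1$. Thus $|\E X_k|\ge8/9$ and $\E|X_k-\E X_k|^2\le1/(81L)$. By independence,
$$\E\left|\frac W{\E W}-1\right|^2\le\Big(1+\frac1{64L}\Big)^n-1\le\frac{\ep^2}{128}.$$
By Chebyshev's inequality, $|W/\E W-1|\le\ep/4$ with probability at least $7/8$. On this event $\widehat Z$ has relative error at most $(1+\ep/4)^2-1\le9\ep/16$.

The algorithm performs $n^2mL$ updates, each of which solves one linear system. Appendix \ref{section:precision} shows that polynomially many bits of precision suffice.

For the deterministic statement, let $h(z)=\per(I+z(A-I))$. By part (i), $h$ has no zero in $|z|<1/\beta$. There $|h|\le\|I+z(A-I)\|^n\le(4/3)^n$. The $k$-th Taylor coefficient of $h$ is $\sum_{|S|=k}\per((A-I)_S)$, which can be computed with $n^{O(k)}$ operations. Now apply Lemma \ref{lemma:taylor}.
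\end{proof}

\section{Treatment outside the ball: proof of Theorem \ref{theorem:main}(iii)}\label{section:outside}

We may assume that $1/3<r<1$. The zeros come from multiples of a reflection.

\begin{lemma}\label{lemma:zero}
Let $\Pi_n$ be the matrix of order $n$ with all entries $1/n$, and put $A_n(z)=I+z(2\Pi_n-I)$, so that $\|A_n(z)-I\|=|z|$. Then $\per(A_n(z))=0$ for some $n$ and some $|z|<r$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:zero})
Expanding over principal submatrices of $\Pi_n$ gives
$$\per(A_n(z))=(1-z)^nq_n(w),\qquad w=\frac{2z}{1-z},\qquad q_n(w)=\sum_{k=0}^nw^k\prod_{j=0}^{k-1}\Big(1-\frac jn\Big).$$
Suppose that none of these functions vanishes in $|z|<r$. Then $h_n(z)=\frac1n\log q_n(w)$ is holomorphic in this disc, with $h_n(0)=0$. Also $\Re h_n\le\log(1+|w|)$ is bounded above, uniformly in $n$. So the $h_n$ are locally uniformly bounded.

For real $0<z<1/3$ we have $0<w<1$ and $1\le q_n(w)\le1/(1-w)$, so $h_n(z)\to0$. By Vitali's theorem, $h_n\to0$ throughout $|z|<r$.

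Now take a real $z\in(1/3,r)$, so that $w>1$. Choose $0<\eta<1$ with $(1-\eta)w>1$. The term $k=\lfloor\eta n\rfloor$ shows that $q_n(w)\ge((1-\eta)w)^{\lfloor\eta n\rfloor}$. Hence $\liminf h_n(z)>0$, a contradiction.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:main}(iii))
By Lemma \ref{lemma:zero} there is a matrix $G$ with $\|G-I\|<r$ and $\per(G)=0$. Choose one of least order. Let $q$ be the permanent of $G$ with its first row and column deleted. That submatrix is also at distance less than $r$ from the identity, so $q\ne0$ by minimality.

The permanent of $G$ is an affine function of $g_{11}$ with slope $q$. We can therefore move the other entries to nearby points of $\Q(i)$ and solve for $g_{11}$. Thus we may assume that $G$ is a fixed matrix over $\Q(i)$.

Let $M$ be any rational matrix of order $m$. Choose a rational $\eta>0$, of polynomial size, with $\eta\|M\|\le r-\|G-I\|$. Put
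$$A=I_m\otimes G+\eta\,M\otimes e_1e_1^T.$$
Then $\|A-I\|\le r$. We expand the permanent of this sum according to the set $S$ of rows and the set $S'$ of columns used by the second summand. Both consist of first indices of blocks. The complementary submatrix of $I_m\otimes G$ has permanent zero unless each of its blocks is square, that is, unless $S=S'$. In that case a block meeting $S$ contributes $q$, and any other block contributes $\per(G)=0$. Consequently
$$\per(A)=(\eta q)^m\per(M).$$
So an approximation to $|\per(A)|$ within a factor of $2$ gives $\per(M)^2$ within a factor of $4$. The latter problem is \#P-hard under polynomial-time Turing reductions, by Aaronson and Arkhipov \cite[Section 4]{AA}.
\end{proof}

\section{Application: matrices with large permanent}\label{section:large}

For the upper bound in Theorem \ref{theorem:large} we start, as in \cite{BD}, from Glynn's estimator and a Khintchine-type inequality. The gain comes from a bound on the gradient, used in Herbst's argument.

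Let $x=(e^{i\phi_1},\dots,e^{i\phi_n})$ be uniform on $\T^n$. We need two known facts. The first is the logarithmic Sobolev inequality on the circle \cite{We}, which extends to products. For real Lipschitz functions $g$ of the angles,
\begin{equation}\label{eqn:lsi}
\E[g^2\log g^2]-\E[g^2]\log\E[g^2]\le2\,\E\|\nabla g\|^2.
\end{equation}
The second is due to K\"onig, Sch\"utt and Tomczak-Jaegermann \cite{KST}. For $a\in\C^n$,
\begin{equation}\label{eqn:khintchine}
\E\Big|\sum_ja_jx_j\Big|\le\frac{\sqrt\pi}2\|a\|+\Big(1-\frac{\sqrt\pi}2\Big)\max_j|a_j|.
\end{equation}

\begin{proof}(of Theorem \ref{theorem:large})
{\bf Upper bound.} Put $F(x)=n-\sum_i|(Ax)_i|$. Expanding the product shows that $\per(A)=\E\prod_i\bar x_i(Ax)_i$. As $u\le e^{u-1}$ for $u\ge 0$, we get
$$|\per(A)|\le\E e^{-F}.$$

We claim that $\|\nabla F\|^2\le2F$ wherever $F$ is differentiable. Given such a point $x$, choose $u\in\T^n$ with $u^*Ax=\sum_i|(Ax)_i|$, and put $v=A^*u$. Then $\|v\|^2\le n$. The function $x'\mapsto n-\Re(v^*x')$ is at least $F$, with equality at $x$, so the two have the same gradient at $x$. Hence
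$$\|\nabla F\|^2=\sum_j\big(\Im(\bar v_jx_j)\big)^2\le\|x-v\|^2\le2n-2\Re(v^*x)=2F.$$

Let $h(\lambda)=\log\E e^{-\lambda F}$. Applying \eqref{eqn:lsi} to $g=e^{-\lambda F/2}$ gives $\lambda h'-h\le-\lambda^2h'$. This says that $(1+\lambda)h(\lambda)/\lambda$ is non-increasing for $\lambda>0$. Its limit at $0$ is $-\E F$, so $h(1)\le-\E F/2$. Every row of $A$ has norm at most $1$, and therefore \eqref{eqn:khintchine} gives
$$\E F\ge\Big(1-\frac{\sqrt\pi}2\Big)\Delta(A)\ge\frac{\Delta(A)}9.$$
Thus $|\per(A)|\le e^{-\Delta(A)/18}$.

The entries of $A$ with modulus greater than $1/\sqrt2$ lie in distinct rows and columns. Extend their positions to a permutation, and let $P\in\CP_n$ carry the phases of $A$ along it. A row without such an entry contributes at least $1-1/\sqrt2$ to $\Delta(A)$, and at most $1$ to $n-\Re\tr(P^*A)$. Any other row contributes equally to both. Hence
$$\|A-P\|_{HS}^2\le2\big(n-\Re\tr(P^*A)\big)\le2(2+\sqrt2)\Delta(A)\le7\Delta(A).$$

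{\bf Lower bound.} Replacing $A$ by $P^*A$, we may assume that $P=I$ and $r>0$. The largest entry in each row is then on the diagonal. So $\Delta(A)=\sum_kd_k$, where $d_k=1-|a_{kk}|$. Lemma \ref{lemma:product} with $y=0$ gives
$$\per(A)=\prod_{k=1}^nw_k,\qquad w_k=\langle1+\sigma_k/3\rangle_{k-1}.$$
By the convex hull property, $|w_k|\ge2/3$.

As $\|A\|\le1$, the off-diagonal parts of the $k$-th row and column of $A$ have squared norm at most $1-|a_{kk}|^2\le2d_k$. Since $B=3(A-I)$, this means $\|\row_k\|\|\col_k\|\le18d_k$. By \eqref{eqn:sigma:small} and the convex hull property, $|w_k-a_{kk}|\le6d_k/(1-3r)$. Hence
$$|w_k|\ge1-\frac{7d_k}{1-3r}.$$
For $2/3\le u\le1$ we have $\log u\ge-\frac32(1-u)$. It follows that $\log|w_k|\ge-11d_k/(1-3r)$, and we sum over $k$.
\end{proof}

\section{Application: proof of Theorem \ref{theorem:spin}}\label{section:spin}

We need one more tiltable variable. It is built from Ferguson's Dirichlet process \cite{Fe} with parameter $\alpha\nu$, where $\nu$ is the measure of Example \ref{example:photon}. This process is a random probability measure $\mu$ on $\T$. By the Cifarelli--Regazzini identity \cite{CR}, for every continuous function $h$ on $\T$ with $|h|<1$,
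\begin{equation}\label{eqn:dirichlet}
\E\Big(1-\int h\,d\mu\Big)^{-\alpha}=\exp\Big(-\alpha\int\log(1-h)\,d\nu\Big).
\end{equation}
The identity is usually stated for real $h$. It extends to complex $h$ by analytic continuation.

\begin{lemma}\label{lemma:dirichlet}
The variable $Y=\int\zeta\,d\mu(\zeta)$ is $\alpha$-tiltable, and $\E(1-sY)^{-\alpha}=e^{\alpha s/2}$ for $s\in\D$.
\end{lemma}

\begin{proof}(of Lemma \ref{lemma:dirichlet})
The moments of $\nu$ give $-\int\log(1-s\zeta)\,d\nu=s/2$. So the second assertion follows from \eqref{eqn:dirichlet}.

For $s\in\D$, the M\"obius map $h_s(\zeta)=\zeta/(1-s\zeta)$ sends $\Db$ bijectively onto a closed disc. By convexity, that disc contains $W_s=\int h_s\,d\mu$. Define
$$Y(s):=h_s^{-1}(W_s)=\frac{W_s}{1+sW_s}\in\Db.$$
This is holomorphic in $s$, since $1+sW_s=\int(1-s\zeta)^{-1}d\mu$ has positive real part.

Fix $s$, let $z$ be small, and put $p=(1-zh_s)^{-\alpha}$. We have
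$$(1-zh_s(\zeta))(1-s\zeta)=1-(s+z)\zeta.$$
Hence $\E[p(Y)(1-sY)^{-\alpha}]=e^{\alpha(s+z)/2}$. By the same identity and \eqref{eqn:dirichlet},
$$\E\,p(Y(s))=\E(1-zW_s)^{-\alpha}=e^{\alpha z/2}.$$
So \eqref{eqn:tilt} holds for this $p$. Comparing coefficients of $z$, it holds for every power of $h_s$. Since $h_s(\Db)$ is a disc, every function holomorphic near $\Db$ is a uniform limit on $\Db$ of polynomials in $h_s$. This proves \eqref{eqn:tilt} in general.
\end{proof}

\begin{proof}(of Theorem \ref{theorem:spin})
Take $\alpha=N/2$ and $B=J/\alpha$, so that $\|B\|<1$. Let $Y_1,\dots,Y_n$ be independent copies of the variable in Lemma \ref{lemma:dirichlet}. By Theorem \ref{theorem:general}, it suffices to show that $\E f(Y)=Z_N(J)$.

Write $(\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1)$. Lemma \ref{lemma:dirichlet} gives
\begin{equation}\label{eqn:moments}
\E Y_i^k=\frac{(\alpha/2)^k}{(\alpha)_k}.
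\end{equation}
For $v_1,\dots,v_n\in\R^N$, expand
$$\Phi(v):=\exp\Big(\frac12\sum_{i,j}b_{ij}\,v_i\cdot v_j\Big)=\sum_{k_1,\dots,k_n\ge0}H_k(v),$$
where $H_k$ is homogeneous of degree $k_i$ in $v_i$. Let $x=(x_1,\dots,x_n)$ consist of independent uniform unit vectors. Then $\E H_k(x)=0$ unless every $k_i$ is even.

Let $R_ix_i$ be independent standard Gaussian vectors in $\R^N$, written in polar form, so that $\E R_i^{2k}=2^k(\alpha)_k$. For small $t_i\ge0$, the Gaussian integral gives
$$f(t)=\E\,\Phi\big(\sqrt{t_1}R_1x_1,\dots,\sqrt{t_n}R_nx_n\big)=\sum_k\E H_{2k}(x)\prod_i2^{k_i}(\alpha)_{k_i}t_i^{k_i}.$$
This is therefore the Taylor series of $f$, which converges uniformly on $\Db^n$. Averaging it with \eqref{eqn:moments} yields
$$\E f(Y)=\sum_k\alpha^{k_1+\dots+k_n}\,\E H_{2k}(x)=\E\,\Phi(\sqrt\alpha\,x)=Z_N(J).$$

For the algorithm, assume $r>0$, and let $h(z)=Z_1(zJ)$. On $|z|<1/(2r)$ this function has no zeros, and $|h|\le e^{n/4}$. Its $k$-th Taylor coefficient is $\E(x^TJx)^k/(2^kk!)$, which can be computed with $n^{O(k)}$ operations by expanding the power. Now apply Lemma \ref{lemma:taylor}.
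\end{proof}

\section{Open problems}\label{section:problems}

The deterministic algorithm in Theorem \ref{theorem:main}(ii) is only quasi-polynomial. We do not know whether a deterministic polynomial-time algorithm exists.

The matrices in Lemma \ref{lemma:zero} are neither real nor unitary. It would be interesting to find the thresholds for these two classes. For linear optics the unitary case is the important one.

Finally, Theorem \ref{theorem:large}(ii) assumes closeness to $\CP_n$ in operator norm. We expect that a condition on the individual rows is enough. This would cover, for example, reflections in subspaces that are spread over many coordinates.

\begin{conjecture}
There are constants $\delta,C>0$ such that every complex matrix with $\|A\|\le1$ and $|a_{ii}|\ge1-\delta$ for all $i$ satisfies $|\per(A)|\ge e^{-C\Delta(A)}$.
\end{conjecture}

\appendix

\section{Rounding errors}\label{section:precision}

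We check that the randomized algorithm of Section \ref{section:inside} runs in polynomial time on a Turing machine. For $t,\tilde t\in\Db^n$, formula \eqref{eqn:sigma} gives
$$\sigma_i(t)-\sigma_i(\tilde t)=\row_i(I-T'B')^{-1}(T'-\widetilde T')(I-B'\widetilde T')^{-1}\col_i.$$
Hence $|\sigma_i(t)-\sigma_i(\tilde t)|\le(1-\beta)^{-2}\max_j|t_j-\tilde t_j|$.

The angle of $\xi$ has distribution function $(\phi+\sin\phi)/2\pi$ on $[0,2\pi]$, whose inverse is H\"older continuous. So $O(b)$ random bits produce, in polynomial time, a point of $\Q(i)\cap\Db$ that is coupled to lie within $2^{-b}$ of $\xi$.

In each update \eqref{eqn:update} we use this point and compute $\sigma_i$ exactly. We then round the real and imaginary parts of the new coordinate towards zero, to $b$ binary digits. The state stays in $\Db^n$. Since $|3+\sigma_i|\ge2$, an update multiplies the largest coordinate error by at most $(1-\beta)^{-2}$, and adds $O(2^{-b})$.

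A run consists of $nm$ updates. Thus $b=O_r(nm+\log(n/\ep))$ keeps every record within $\ep/16n$ of its exact value. Each $X_k$ has modulus at least $8/9$, so rounding changes $\widehat Z$ by a relative error of at most $e^{\ep/14}-1\le\ep/7$. Together with the error $9\ep/16$ from Section \ref{section:inside}, the total relative error is less than $\ep$.

\end{document}
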